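\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\F{\mathcal F}
\def\ba{\mathbf a}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title{An Evans--Krylov theorem for backward stochastic Bellman equations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct classical solutions of the fully nonlinear backward stochastic
partial differential equation
$$
-du=\big[F(t,x,Du,D^2u)+\tfrac12\sigma^0\sigma^{0*}\!:\!D^2u+\sigma^0\!:\!D\psi\big]dt
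-\psi\,dW_t,\qquad u(T)=g,
$$
where $F$ is a uniformly elliptic Bellman operator whose coefficients are It\^o
processes, and $g$ depends on $\omega$ in a merely measurable way. The solution
is unique. Its Hessian is bounded by a deterministic constant, almost surely
continuous in $(t,x)$, and H\"older continuous in the mean. This gives the $C^2$
regularity of the value function in non-Markovian control problems with
controlled diffusion. An example shows that the conclusion is false if the control
is also allowed in $\sigma^0$.
\end{abstract}

\section{Introduction}

Let $W$ and $\widetilde W$ be independent finite dimensional Wiener processes.
Denote by $\{\F_t\}$ the augmented filtration of $W$ and by $\{\bar\F_t\}$ that of
$(W,\widetilde W)$. We consider the controlled equation in $\R^d$
\begin{equation}\label{state}
dX_s=b(s,X_s,\theta_s)ds+\sigma(s,X_s,\theta_s)d\widetilde W_s+\sigma^0(s,X_s)dW_s,
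\qquad X_t=x,
\end{equation}
where the control $\theta$ is $\{\bar\F_s\}$-progressively measurable with values in
a compact metric space $\Theta$. The cost and the value function are
$$
\mathcal C(t,x,\theta)=\E\Big[g(X_T)+\int_t^Tf(s,X_s,\theta_s)ds\,\Big|\,\bar\F_t\Big],
\qquad V(t,x)=\essinf_\theta\mathcal C(t,x,\theta).
$$
The data are random: $b,\sigma,\sigma^0,f$ are adapted to $\{\F_t\}$ and $g$ is
$\F_T$-measurable. Put $a=\frac12\sigma\sigma^*$ and, for a pair $z=(p,M)$ made of a
vector and a symmetric matrix,
$$
\ell(t,x,\theta,z)=a(t,x,\theta)\!:\!M+b(t,x,\theta)\cdot p+f(t,x,\theta),\qquad
F(t,x,z)=\min_{\theta\in\Theta}\ell(t,x,\theta,z).
$$
Dynamic programming leads formally to the stochastic Hamilton--Jacobi--Bellman
equation
\begin{equation}\label{hjb}
-du=\big[F(t,x,Du,D^2u)+\tfrac12\sigma^0\sigma^{0*}\!:\!D^2u+\sigma^0\!:\!D\psi\big]dt
-\psi\,dW_t,\qquad u(T)=g,
\end{equation}
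for a pair $(u,\psi)$ of adapted random fields. Here
$\sigma^0\!:\!D\psi=\sum_{i,l}\sigma^0_{il}\partial_i\psi_l$.

For deterministic data and uniformly elliptic $a$, the existence of a classical
solution is the theorem of Evans \cite{Ev} and Krylov \cite{Kr87}. For random data
the equation was introduced by Peng \cite{Pe92}. He showed that a sufficiently
smooth solution is the value function, and he solved the equation in Sobolev spaces
when the diffusion does not contain the control. The case of a controlled diffusion,
in which the equation is fully nonlinear, is on his list of open problems
\cite{Pe99}; see also the discussion of classical solutions in \cite{MDST}.

The classical theory developed since then concerns linear and semilinear equations.
Tang and Wei \cite{TW} work in H\"older spaces of $L^2$-valued functions, with
deterministic leading coefficients. Li, Tang and Ye \cite{LTY} prove Schauder
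estimates with random coefficients, and apply them on the torus to stochastic Bellman
equations whose diffusion is independent of the control. For the fully nonlinear
equation, Qiu obtained weak solutions in a special case \cite{Q17}, and a theory of
viscosity solutions \cite{Q18,Q26}. To our knowledge no earlier result gives
continuous second derivatives of $V$ when $\sigma$ is controlled and the data are
only measurable functions of the path of $W$.

We prove such a result. Assume that $a$ is uniformly elliptic, that $a,b,f,g$ have
bounded first and second derivatives in $x$, and that $a,b,f$ vary in time like It\^o
processes with bounded characteristics. The coefficient $\sigma^0$ is taken smooth and
periodic in $x$; for instance it may be zero or independent of $x$. Then
(Theorem \ref{main}) equation (\ref{hjb}) has a unique classical solution, which is
$V$. Its Hessian is bounded, almost surely continuous on $[0,T]\times\R^d$, and
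H\"older continuous in the mean. We also show (Proposition \ref{counter}) that $V$
need not be twice differentiable if $\sigma^0$ depends on the control, all the other
assumptions being kept. Thus the question of $C^2$ regularity has a positive answer
when the control acts on the noise $\widetilde W$, and a negative one when it acts on
the noise which drives the coefficients.

Our a priori bound has a parallel in the method used by Confortola \cite{Co} for dissipative backward
equations. There the martingale term is removed by conditioning, and a one-sided
inequality for the convex function $|Y|^2$ gives a bound in $L^\infty(\Omega)$.
Interpolation carries the information to a stronger norm, and the solution is continued
backward by steps of fixed length. We borrow the steps of fixed length in Proposition \ref{bound}, where the role of $|Y|^2$ is played by a
finite family of convex functions of $(Du,D^2u)$. The deterministic theory relies on
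the equation satisfied by $\partial_tu$, a derivative which does not exist here. But its
substitute $-F(t,x,Du,D^2u)$ is convex in $(Du,D^2u)$, so that one half of that equation
survives conditioning, and one half turns out to be enough.

A second difficulty is that $D^2u$ may contain an arbitrary bounded martingale. Hence its
oscillation on small cylinders does not decay at a uniform rate, and the usual iteration
is not available. We replace it by two arguments: one averages in time, and the other
works at the first time of discontinuity.

Two further tools are borrowed. The use of finitely many pure second derivatives with a
quadratic correction comes from the deterministic theory, see \cite[Section 17.4]{GT}
and \cite{Kr87}. The alternation of deterministic evolution and conditional expectation
was used for first order equations by Cardaliaguet and Souganidis \cite{CS}.

Section \ref{S2} contains the assumptions and the results quoted from the literature.
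Section \ref{S3} gives a priori estimates for a simplified equation, in which information
arrives at discrete times. In Section \ref{S4} we pass to the limit and prove the main
theorem. Section \ref{S5} treats the control problem and the counterexample.

\section{Notations and setting}\label{S2}

We take for $(\Omega,\F,\P)$ the canonical space of $W$; the process $\widetilde W$ lives
on a second factor. We write $\E_t$ and $\bar\E_t$ for conditional expectation given
$\F_t$ and $\bar\F_t$. On random fields they are computed with regular conditional
probabilities, and martingales are taken continuous. Unless otherwise stated, adapted
refers to $\{\F_t\}$.

We set $J\varphi=(D\varphi,D^2\varphi)$. Norms are Euclidean, $B_r(y)$ is an open ball,
and $\osc_B\varphi=\sup_{y,y'\in B}|\varphi(y)-\varphi(y')|$. We fix an even mollifier
$\chi_r$ supported in $B_r(0)$. Comparing $J\varphi$ with $J\varphi*\chi_r$ gives the
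interpolation inequality
\begin{equation}\label{interp}
|J\varphi(y)|\le\osc_{B_r(y)}J\varphi+Cr^{-d-2}\int_{B_r(y)}|\varphi|,
\qquad 0<r\le1,\quad\varphi\in C^2 .
\end{equation}
A family of random fields is called \emph{dominated} if all its members are bounded on
$[0,T]\times\R^d$ by one random variable having moments of every order.

\begin{hypothesis}\label{H}
There are constants $K>\lambda>0$ such that:
\begin{description}
\item[1.] $b,\sigma,f$ are adapted and continuous in $(t,x,\theta)$, and $\sigma$ is
$K$-Lipschitz in $x$. The triple $\ba=(a,b,f)$ is $C^2$ in $x$, and
$$|\ba|+|D\ba|+|D^2\ba|\le K,\qquad a\ge\lambda I .$$
\item[2.] For $t\le s$ and every fixed $(x,\theta)$, almost surely
$$
|\E_t[\ba(s)-\ba(t)]|+\E_t|\ba(s)-\ba(t)|^2+\E_t|D\ba(s)-D\ba(t)|^2\le K(s-t).
$$
\item[3.] $g$ is $\F_T$-measurable and $C^2$ in $x$, with $|Jg|\le K$ and
$\E|g(0)|^2<\infty$.
\item[4.] $\sigma^0$ is progressively measurable, smooth in $x$, and $2\pi$-periodic in
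each coordinate of $x$. It is bounded by a deterministic constant, and so is each of its
derivatives in $x$.
\end{description}
\end{hypothesis}

Hypothesis \ref{H} is in force until the end of Section \ref{S4}. The letters $c,C$ denote
positive constants depending only on the dimensions, on $\lambda,K,T$ and on the bounds for
$\sigma^0$, unless more is indicated.

Let $\Phi_t(y)=y+\int_0^t\sigma^0(s,\Phi_s(y))dW_s$. This is a flow of smooth
diffeomorphisms \cite[Chapter 4]{Ku}, and we put $\Phi_{t,s}=\Phi_s\circ\Phi_t^{-1}$. The
fields $\Phi_t(y)-y$ and $(D\Phi_t)^{-1}$ are periodic. By the usual moment estimates and
the Sobolev embedding on the torus, they are dominated, and so is each of their derivatives.
The chain rule reads
$$
J(\varphi\circ\Phi_t)(y)=\Gamma_t(y)\,J\varphi(\Phi_t(y)),\qquad
\Gamma_t(p,M)=\Big(D\Phi_t^*p,\ D\Phi_t^*M\,D\Phi_t+\sum_ip_iD^2\Phi^i_t\Big).
$$
The substitution $x=\Phi_t(y)$ turns an operator $a\!:\!D^2+b\cdot D$ into
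$\hat a\!:\!D^2+\hat b\cdot D$, where
\begin{equation}\label{hat}
\hat a=(D\Phi_t)^{-1}a\,(D\Phi_t^*)^{-1},\qquad
\hat b=(D\Phi_t)^{-1}(b-\hat a\!:\!D^2\Phi_t).
\end{equation}
We fix a continuous, increasing, adapted process $\Lambda\ge1$, with $\Lambda_T$ in every
$L^q(\Omega)$, $q<\infty$, such that $\Lambda_t$ bounds
$$|D\Phi_t|,\quad|\Gamma_t|,\quad|\Gamma_t^{-1}|,\quad|D\Gamma_t|,\quad|\hat a|,\quad
|\hat a^{-1}|,\quad|\hat b|$$
whenever $a\ge\lambda I$ and $|a|,|b|\le K$. If $\sigma^0$ does not depend on $x$ we take
$\Lambda$ constant.

By the It\^o--Wentzell formula, the terms of (\ref{hjb}) containing $\sigma^0$ disappear
along the flow. We require the equation to hold on every trajectory.

\begin{definition}\label{defsol}
An adapted field $u$ is a \emph{classical solution} of (\ref{hjb}) if $u$ and $Ju$ are
almost surely continuous on $[0,T]\times\R^d$, $Ju$ is bounded by a deterministic constant,
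and for every $y$ there is a progressively measurable
$Z(\cdot,y)\in L^2(\Omega\times[0,T])$ such that, almost surely for all $t$,
\begin{equation}\label{lagr}
u(t,\Phi_t(y))=g(\Phi_T(y))+\int_t^TF\big(s,\Phi_s(y),Ju(s,\Phi_s(y))\big)ds
-\int_t^TZ(s,y)dW_s .
\end{equation}
The second unknown is then $\psi(t,\cdot)=Z(t,\Phi_t^{-1}(\cdot))-\sigma^{0*}Du(t,\cdot)$.
\end{definition}

For $\sigma^0=0$, (\ref{lagr}) is just (\ref{hjb}) at every point. In general we shall also
recover (\ref{hjb}) in its original form.

We now recall the deterministic results that we need. For real $\ell_1,\dots,\ell_n$ let
\begin{equation}\label{soft}
m_n(\ell_1,\dots,\ell_n)=-\frac1n\log\sum_je^{-n\ell_j}
=\min_q\Big\{\sum_jq_j\ell_j+\frac1n\sum_jq_j\log q_j\Big\},
\end{equation}
where $q$ runs over probability vectors. This function is smooth and concave, its gradient is
the minimizing $q$, and $|m_n-\min_j\ell_j|\le n^{-1}\log n$.

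\begin{proposition}\label{EK}
Let $a_j\ge\lambda I$, $b_j$, $f_j$ and $D\varphi$ belong to $C_b^\infty(\R^d)$. The problem
$$\partial_tv+m_n\big((a_j\!:\!D^2v+b_j\cdot Dv+f_j)_{j\le n}\big)=0
\ \hbox{ on }[0,h]\times\R^d,\qquad v(h)=\varphi,$$
has a unique solution with $v-\varphi\in C_b^\infty([0,h]\times\R^d)$. The bounds on
$v-\varphi$ and its derivatives depend only on $d,n,h,\lambda$ and the bounds on the data.
\end{proposition}

Indeed, by (\ref{soft}), $v-\varphi$ solves a nondegenerate Bellman equation with smooth
bounded coefficients. The Evans--Krylov theorem \cite[Section 6.4]{Kr87} gives a solution in
$C^{2+\alpha}$, and the Schauder estimates give the higher derivatives. By uniqueness, $v$
depends continuously on bounded data for locally uniform convergence. In particular it depends
measurably on parameters.

\begin{proposition}\label{lin}
Let $L\ge1$.
\begin{description}
\item[(i)] {\rm(Krylov \cite[Chapter 2]{Kr80})} Let $Y$ be an It\^o process on $[t,T]$ with
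drift $\hat b$ and covariance rate $2\hat a$, where $|\hat a|,|\hat a^{-1}|,|\hat b|\le L$.
Then for every Borel $\varphi$
$$\E\int_t^T|\varphi(s,Y_s)|ds\le C(d,T,L)\,\|\varphi\|_{L^{d+1}([0,T]\times\R^d)} .$$
\item[(ii)] {\rm(Krylov--Safonov \cite{KS})} Let $\hat a(t,y),\hat b(t,y)$ be measurable
functions with the same bounds. There is $\kappa=\kappa(d,L)\in(0,1)$, nonincreasing in $L$,
with the following property. If $\rho\le1$ and $v\ge0$ is a $W^{1,2}_{d+1}$ solution of
$\partial_tv+\hat a\!:\!D^2v+\hat b\cdot Dv=0$ in $[t,t+2\rho^2]\times B_{2\rho}(y)$, then
$v(t,y')\ge\kappa\,v(t+\rho^2,y)$ for $y'\in B_\rho(y)$.
\end{description}
\end{proposition}

We shall use (ii) for coefficients which are piecewise smooth in time and smooth in space,
with bounded derivatives. Let $P_{t,s}$ be the transition kernels of the corresponding
diffusion. For $s\ge t+2\rho^2$ and $y'\in B_\rho(y)$, (ii) gives
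$P_{t,s}(y',\cdot)\ge\kappa\nu_s$, where $\nu_s=P_{t+\rho^2,s}(y,\cdot)$. Therefore, for every
bounded Borel $\varphi$ and every real $S$,
\begin{equation}\label{harn}
P_{t,s}\varphi(y')\le S-\kappa\int(S-\varphi)^+d\nu_s+P_{t,s}(\varphi-S)^+(y').
\end{equation}
Chebyshev's inequality gives, for these diffusions as well as for the processes in (i),
\begin{equation}\label{cheb}
\P(|Y_s-Y_t|\ge r)\le CL^2(s-t)r^{-2}.
\end{equation}

\begin{remark}\label{negl}
Let $\varphi_n$ be a dominated sequence of fields which tends to $0$ in measure on
$\Omega\times[0,T]\times B$ for every ball $B$, and let $y\in\R^d$. Fix $\omega$, and let $Y$ be
any process as in (i), with $L=\Lambda_T(\omega)$, starting in $B_1(y)$. By (i) and (\ref{cheb}),
the mean of $\int_t^T|\varphi_n(\omega,s,Y_s)|ds$ is at most
$$
\eps_n=T\|\varphi_n\|_\infty\wedge\inf_{r\ge2}\Big\{C(d,T,\Lambda_T)
\|\varphi_n\|_{L^{d+1}([0,T]\times B_r(y))}+C\Lambda_T^2r^{-2}\|\varphi_n\|_\infty\Big\}.
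$$
The variables $\eps_n$ tend to $0$ in probability, hence in $L^1(\Omega)$.
\end{remark}

The last preliminary is a verification lemma which asks for no regularity of the martingale
part. We prove it in the Appendix.

\begin{lemma}\label{ver}
Let $U$ be an adapted field such that $U$ and $JU$ are continuous, $JU$ is dominated and
$U(T,0)\in L^2(\Omega)$. Suppose that
$$U(t,y)=\E_t\Big[U(T,y)+\int_t^T\beta(s,y)ds\Big]\qquad\hbox{for all }(t,y),$$
where $\beta$ is progressively measurable, dominated and continuous in $y$. Put
$$z=\Gamma^{-1}JU,\qquad \mathcal R(s,y)=\beta(s,y)-F(s,\Phi_s(y),z(s,y)).$$
Let $y\in L^2(\Omega,\F_t)$, let $X$ solve (\ref{state}) with $X_t=\Phi_t(y)$, and set
$Y_s=\Phi_s^{-1}(X_s)$. Then, given $W$, $Y$ is a process as in Proposition \ref{lin}(i) with
$L=\Lambda_T$, and
$$
|U(t,y)-V(t,\Phi_t(y))|\le\|U(T)-g\circ\Phi_T\|_{L^\infty(\Omega\times\R^d)}
+\esssup_\theta\bar\E_t\int_t^T|\mathcal R(s,Y_s)|ds .
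$$
\end{lemma}

\section{A simplified equation}\label{S3}

Let $h=T/n$ and $t_i=ih$, and let $[t]$ be the largest $t_i\le t$. Choose a dense sequence
$\theta^1,\theta^2,\dots$ in $\Theta$. Let $\ell^n_j$ be the function
$\ell(\cdot,\cdot,\theta^j,\cdot)$ with its coefficients convolved in $x$ with $\chi_{1/n}$. These
coefficients, denoted by $\ba_j=(a_j,b_j,f_j)$, satisfy the bounds in 1 and 2 of Hypothesis \ref{H}.
Put
$$F^n=m_n(\ell_1^n,\dots,\ell_n^n),\qquad F^\infty=F,\qquad g^n=g*\chi_{1/n}.$$
For every $\omega$, $F^n([t],x,z)\to F(t,x,z)$ locally uniformly in $(t,x,z)$.

We define $u^n$ backward in time by $u^n(T)=g^n$ and
\begin{equation}\label{scheme}
\left\{\begin{array}{l}
\partial_tu^n+F^n(t_i,x,Ju^n)=0,\qquad t_i\le t<t_{i+1},\\[3pt]
u^n(t_{i+1}-,x)=\E_{t_i}\,u^n(t_{i+1},\Phi_{t_i,t_{i+1}}(x)).
\end{array}\right.
\end{equation}
The derivatives of $\Phi_{t_i,t_{i+1}}$ have bounded conditional moments. So, by
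Proposition \ref{EK} and induction, $u^n$ is well defined and $u^n(t)$ is $\F_{[t]}$-measurable.
On each interval its derivatives of positive order are bounded by deterministic constants, which
for the moment depend on $n$. We set
$$U^n(t,y)=u^n(t,\Phi_{[t]}(y)),\qquad z^n(t,y)=Ju^n(t,\Phi_{[t]}(y)),$$
so that $JU^n=\Gamma_{[t]}z^n$.

The linearization of (\ref{scheme}) on $[t_i,t_{i+1})$ is
$$\mathcal L=\partial_t+\sum_jq_j(t,x)\big(a_j(t_i,x)\!:\!D^2+b_j(t_i,x)\cdot D\big),$$
where $q$ is the gradient of $m_n$ at $(\ell^n_j(t_i,x,Ju^n))_j$. We write $\mathcal L$ in the
variable $y=\Phi_{[t]}^{-1}(x)$ and, for fixed $\omega$, denote by $P^n_{t,s}$ its transition
kernels. They satisfy (\ref{harn}) and (\ref{cheb}) with any $L\ge\Lambda_{[s]}$, and they are
$\F_{t_i}$-measurable for $s\le t_{i+1}$.

\subsection{A priori estimates}

By \cite[Lemma 17.13]{GT} there are finitely many unit vectors $e_k$ such that the matrices
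$e_k\otimes e_k$ span the symmetric matrices, and every $a$ with $\lambda I\le a\le KI$ can be
written as $\sum_k\gamma_ke_k\otimes e_k$ with $c\le\gamma_k\le C$. Let $w_1,\dots,w_N$ be the
linear forms
$$z=(p,M)\mapsto Me_k\cdot e_k,\qquad z\mapsto p_i,\qquad z\mapsto-p_i .$$
Then $|w_k(z)|\le|z|$ for $k\ge1$, and $\sum_{k\ge1}w_k(z)^2\ge c|z|^2$. We add to this list the
convex function $w_0(t,x,z)=-F^n(t,x,z)$.

\begin{lemma}\label{cone}
There is $C_0\ge1$ such that, for all $n\le\infty$ and all $t,x,z,z'$,
$$|z-z'|\le C_0\max_{0\le k\le N}\big(w_k(t,x,z)-w_k(t,x,z')\big).$$
\end{lemma}

\begin{proof}
Let $\mu$ be the maximum. The forms $\pm p_i$ show that $\mu\ge0$ and $|p-p'|\le C\mu$. Using the
minimizer in the definition of $F^n(t,x,z')$ and decomposing its matrix, we get
$$-\mu\le F^n(t,x,z)-F^n(t,x,z')\le\sum_k\gamma_k(M-M')e_k\cdot e_k+C\mu .$$
Each number $(M-M')e_k\cdot e_k$ is at most $\mu$. Hence each is at least $-C\mu$, and
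$|M-M'|\le C\mu$.
\end{proof}

For $R\ge1$, $0<\eps\le1$ and $0\le k\le N$ define
\begin{gather*}
G^n_k(t,x,z)=w_k(t,x,z)+\frac\eps R\sum_{j=1}^N(w_j(z)+R)^2,\\
v^n_k(t,y)=G^n_k\big([t],\Phi_{[t]}(y),z^n(t,y)\big).
\end{gather*}
The functions $G_k^n$ are convex in $z$. On $\{|z|\le R\}$ we have $0\le w_j+R\le2R$ for $j\ge1$.
There the correction $G_k^n-w_k$ lies between $0$ and $4N\eps R$ and is $4N\eps$-Lipschitz.
The next lemma plays the role of dissipativity.

\begin{lemma}\label{sub}
Suppose that $|Ju^n|\le R$ on $[t_l,T]\times\R^d$ almost surely. Then for $t_l\le t\le s\le T$,
almost surely for all $y$ and $k$,
\begin{equation}\label{subeq}
v^n_k(t,y)\le\E_{[t]}\big[P^n_{t,s}v^n_k(s,\cdot)(y)\big]+CR\eps^{-1}(s-t+h).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Between two grid times.} We work on $[t_i,t_{i+1})$ in the variable $x$, write $u=u^n$, and
evaluate $w_k$ and $G_k^n$ at $(t_i,x,Ju)$. Then $w_0=\partial_tu$. Differentiating (\ref{scheme})
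once gives $\mathcal Lw_0=0$ and $|\mathcal L\,Du|\le CR$. Differentiating twice in a unit direction
$e$ and using the concavity of $m_n$ gives
$$\partial_t\partial_{ee}u+\sum_jq_j\,\partial_{ee}\big[\ell^n_j(t_i,x,Ju)\big]\ge0 .$$
Thus $\mathcal Lw_k\ge-C(R+|D^3u|)$ for every $k$. Moreover
$$\mathcal L(w_j+R)^2\ge2(w_j+R)\mathcal Lw_j+2\lambda|Dw_j|^2,\qquad
\sum_{j\ge1}|Dw_j|^2\ge c|D^3u|^2 .$$
Since $0\le w_j+R\le2R$, it follows that
\begin{equation}\label{inside}
\mathcal LG^n_k\ge\frac{c\eps}R|D^3u|^2-C(R+|D^3u|)\ge-CR\eps^{-1}.
\end{equation}

\emph{At a grid time.} Fix $x$, and put $\phi=\Phi_{t_i,t_{i+1}}$ and
\begin{gather*}
z^-=Ju(t_{i+1}-,x),\qquad z^+=Ju(t_{i+1},\phi(x)),\\
\bar z=\E_{t_i}z^+,\qquad\delta^2=\E_{t_i}|z^+-\bar z|^2 .
\end{gather*}
The variables $\phi(x)-x$, $D\phi(x)-I$ and $D^2\phi(x)$ are stochastic integrals over
$[t_i,t_{i+1}]$. They have conditional mean zero and conditional $L^4$ norm at most $C\sqrt h$. By
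the chain rule, $z^-=\E_{t_i}[(I+\Xi)z^+]$ for a random linear map $\Xi$ with
$|\E_{t_i}\Xi|+\E_{t_i}|\Xi|^2\le Ch$. Writing $z^+=\bar z+(z^+-\bar z)$ we obtain
\begin{equation}\label{j1}
|z^--\bar z|\le CRh+C\sqrt h\,\delta .
\end{equation}

By Taylor's formula, the increment $\Delta\ba_j=\ba_j(t_{i+1},\phi(x))-\ba_j(t_i,x)$ equals
$$\ba_j(t_{i+1},x)-\ba_j(t_i,x)+D\ba_j(t_{i+1},x)(\phi(x)-x)+O(|\phi(x)-x|^2).$$
Subtracting $D\ba_j(t_i,x)(\phi(x)-x)$ does not change its conditional mean. So condition 2 of
Hypothesis \ref{H} gives $|\E_{t_i}\Delta\ba_j|+\E_{t_i}|\Delta\ba_j|^2\le Ch$. Let $q$ be the
minimizer in (\ref{soft}) for $F^n(t_i,x,\bar z)$. It is $\F_{t_i}$-measurable and $\ell_j^n$ is
affine in $z$, hence
\begin{align}
w_0(t_i,x,\bar z)-\E_{t_i}w_0(t_{i+1},\phi(x),z^+)
&\le\sum_jq_j\,\E_{t_i}\big[\ell^n_j(t_{i+1},\phi(x),z^+)-\ell^n_j(t_i,x,z^+)\big]\nonumber\\
&\le CRh+C\sqrt h\,\delta .\label{j2}
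\end{align}
For $k\ge1$ we have $w_k(\bar z)=\E_{t_i}w_k(z^+)$, and
\begin{equation}\label{j3}
\sum_{j\ge1}(w_j(\bar z)+R)^2\le\E_{t_i}\sum_{j\ge1}(w_j(z^+)+R)^2-c\delta^2 .
\end{equation}
As $G^n_k$ is $C$-Lipschitz on $\{|z|\le R\}$, (\ref{j1})--(\ref{j3}) yield
$$
G^n_k(t_i,x,z^-)-\E_{t_i}G^n_k(t_{i+1},\phi(x),z^+)
\le CRh+C\sqrt h\,\delta-\frac{c\eps}R\delta^2\le CR\eps^{-1}h .
$$
By continuity this holds almost surely for all $x$. Taking $x=\Phi_{t_i}(y)$,
\begin{equation}\label{jump}
v^n_k(t_{i+1}-,y)\le\E_{t_i}v^n_k(t_{i+1},y)+CR\eps^{-1}h .
\end{equation}

Now apply alternately (\ref{inside}), through the maximum principle, and (\ref{jump}). The kernels
on $[t_i,t_{i+1}]$ commute with $\E_{t_i}$, and $(t,s]$ contains at most $1+(s-t)/h$ grid times.
This proves (\ref{subeq}).
\end{proof}

\begin{proposition}\label{bound}
There is a constant $R\le C$ such that, for all large $n$, $|Ju^n|\le R$ on $[0,T]\times\R^d$
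almost surely.
\end{proposition}

\begin{proof}
Let $R_i=1+\|Ju^n\|_{L^\infty(\Omega\times[t_i,T]\times\R^d)}$, the supremum being taken over all
times in $[t_i,T]$. This number is finite, and $R_n\le1+K$. Let $i<l$. Apply Lemma \ref{sub} with
$R=R_i$, $t\in[t_i,t_l]$ and $s=t_l$. At time $t$ we get
$$w_k\le G^n_k\le CR_l+4N\eps R_i+CR_i\eps^{-1}(t_l-t_i).$$
Lemma \ref{cone} with $z'=0$ turns these one-sided bounds into
$$R_i\le C_1\big(R_l+\eps R_i+\eps^{-1}(t_l-t_i)R_i\big),$$
with $C_1\ge1$ independent of $n$ and $\eps$. Choose $\eps=1/(4C_1)$ and $T_0=\eps^2$. Then
$R_i\le2C_1R_l$ whenever $t_l-t_i\le T_0$. The length $T_0$ does not depend on $R_l$ or on $n$. If
$h\le T_0/2$, we reach time $0$ in at most $1+2T/T_0$ such steps.
\end{proof}

From now on $R\ge1$ is this constant and $\eps=1/(8NC_0)$. The functions $v_k^n$ are then uniformly
bounded, and Lemma \ref{cone} gives, for $n\le\infty$,
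\begin{equation}\label{coneG}
|z-z'|\le2C_0\max_k\big(G^n_k(t,x,z)-G^n_k(t,x,z')\big),\qquad|z|,|z'|\le R .
\end{equation}

\subsection{H\"older estimate in the mean}

We need the estimate both for almost every time and at the grid times. We therefore use the measure
$\mu_n=dt+h\sum_{i=0}^n\delta_{t_i}$ on $[0,T]$.

\begin{proposition}\label{holder}
For every $L\ge1$ there are $\alpha\in(0,1)$ and $C_L$ such that, for all large $n$, all $y$ and all
$r>0$,
$$\E\int_{[0,T]}\mathbf 1_{\{\Lambda_{[t]}\le L\}}\osc_{B_r(y)}z^n(t,\cdot)\,\mu_n(dt)
\le C_L(r+\sqrt h)^\alpha .$$
\end{proposition}

\begin{proof}
In this proof the constants may depend on $L$. Fix $y$, omit the index $n$, and set
$$
\iota_t=\mathbf 1_{\{\Lambda_{[t]}\le L\}},\qquad S_k(t,r)=\sup_{B_r(y)}v_k(t,\cdot),\qquad
\Delta(t,r)=\sum_k\big(S_k(t,r)-v_k(t,y)\big).
$$
Suppose that $\iota_s=1$. Then $G_k([s],\Phi_{[s]}(\cdot),\cdot)$ is $C$-Lipschitz in both arguments
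for $|z|\le R$. By (\ref{coneG}), for every $y'\in B_r(y)$,
\begin{equation}\label{equiv}
c\osc_{B_r(y)}z(s)-Cr\le\sum_k\big(S_k(s,r)-v_k(s,y')\big)\le C\osc_{B_r(y)}z(s)+Cr .
\end{equation}
In particular the middle term is at least $c\Delta(s,r)-Cr$ on the whole ball.

Let $\sqrt h\le\rho\le1$, let $\eta$ be a multiple of $h$ in $[2\rho^2,3\rho^2]$, and put
$s=t+\eta\le T$ and $r=A\rho$. The number $A\ge2$ will be chosen later. By (\ref{cheb}),
$\nu_s(B_r(y))\ge1/2$ when $A$ is large. We apply (\ref{harn}) to $\varphi=v_k(s,\cdot)$ and
$S=S_k(s,r)$, take the supremum over $y'\in B_\rho(y)$, and then sum over $k$. The measure $\nu_s$ is
the same for all $k$, so (\ref{equiv}) applies to the sum of the integrals against it. The function
$(\varphi-S)^+$ vanishes on $B_r(y)$. On $B_{2^jr}(y)\setminus B_{2^{j-1}r}(y)$ it is at most
$\Delta(s,2^jr)$, and this annulus has probability at most $CA^{-2}4^{-j}$. Thus, on $\{\iota_s=1\}$,
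\begin{align*}
\sum_k\sup_{B_\rho(y)}P_{t,s}v_k(s,\cdot)\le{}&\sum_kv_k(s,y)+(1-c_2)\Delta(s,A\rho)\\
&+C_2A^{-2}\sum_{j\ge1}4^{-j}\Delta(s,2^jA\rho)+CA\rho ,
\end{align*}
where $c_2\in(0,1)$ and $C_2$ do not depend on $A$. On $\{\iota_s=0\}$ we only use that the left side
is bounded.

Multiply (\ref{subeq}) by $\iota_t$, which is $\F_{[t]}$-measurable and not smaller than $\iota_s$.
We find
\begin{align*}
\E[\iota_t\Delta(t,\rho)]\le{}&(1-c_2)\E[\iota_s\Delta(s,A\rho)]
+C_2A^{-2}\sum_{j\ge1}4^{-j}\E[\iota_s\Delta(s,2^jA\rho)]\\
&+H(t+\eta)-H(t)+CA\rho ,
\end{align*}
where $H(t)=\E[\iota_t(\sum_kv_k(t,y)-C)]$ is a bounded function.

For a given $t$ the increment of $H$ need not be small, but it telescopes on integration. Indeed the
shift by $\eta$ carries $\mu_n|_{[0,T-\eta]}$ to $\mu_n|_{[\eta,T]}$, and intervals of length $\eta$
have measure at most $C\rho^2$. Hence the bounded nondecreasing function
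$\varpi(r)=\E\int\iota_t\Delta(t,r)\mu_n(dt)$ satisfies
$$\varpi(\rho)\le(1-c_2)\varpi(A\rho)+C_2A^{-2}\sum_{j\ge1}4^{-j}\varpi(2^jA\rho)+CA\rho,
\qquad\sqrt h\le\rho\le1 .$$
(If $\eta>T$ this is trivial.) Fix $A$ so large that also $C_2A^{-2}\le c_2/2$, and then
$\alpha\in(0,1)$ such that $(1-c_2/2)A^\alpha<1$. Since $\sum_{j\ge1}4^{-j}2^{j\alpha}\le1$, the finite
number $Q=\sup_{\rho\ge\sqrt h}\rho^{-\alpha}\varpi(\rho)$ satisfies $Q\le(1-c_2/2)A^\alpha Q+C$.
Therefore $Q\le C$, and (\ref{equiv}) concludes the proof.
\end{proof}

\section{The general case}\label{S4}

\subsection{Convergence of the approximations}

\begin{proposition}\label{conv}
There is an adapted field $U$ with the following properties. Almost surely $U$ and $DU$ are continuous,
$U(T)=g\circ\Phi_T$, and $z(t,\cdot)=\Gamma_t^{-1}JU(t,\cdot)$ is a weakly$^*$ continuous function of $t$
with values in $L^\infty(\R^d)$, bounded by $R$. Along a subsequence, $z^n\to z$ almost everywhere on
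$\Omega\times[0,T]\times\R^d$. For almost every $y$,
\begin{equation}\label{mild}
U(t,y)=\E_t\Big[g(\Phi_T(y))+\int_t^TF(s,\Phi_s(y),z(s,y))ds\Big],\qquad 0\le t\le T .
\end{equation}
\end{proposition}

\begin{proof}
The fields $\beta^n(t,y)=F^n([t],\Phi_{[t]}(y),z^n(t,y))$ are uniformly bounded. By (\ref{scheme}),
$$U^n(t,y)=\E_{[t]}\Big[g^n(\Phi_T(y))+\int_t^T\beta^n(s,y)ds\Big].$$
Define $\bar U^n$ by the same formula with $\E_t$ in place of $\E_{[t]}$. For $t_i\le t<t_{i+1}$,
\begin{equation}\label{en}
e^n(t,y):=\bar U^n(t,y)-U^n(t,y)=(\E_t-\E_{t_i})U^n(t_{i+1},y).
\end{equation}
Since $|JU^n|\le R\Lambda_T$, Doob's inequality shows that the sequence $J\bar U^n$ is dominated. For each
fixed $n$ the third derivatives are dominated too, so $\bar U^n$ and $J\bar U^n$ have continuous versions.

The variable $e^n(t,y)$ is the increment between $[t]$ and $t$ of the martingale with final value
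$g^n(\Phi_T(y))+\int_0^T\beta^nds$. By orthogonality of the increments,
\begin{equation}\label{esmall}
\E\int_0^T|e^n(t,y)|^2dt=O(h),\quad\hbox{locally uniformly in }y .
\end{equation}
Next, $\osc_{B_r(y)}JU^n\le\Lambda_T(\osc_{B_r(y)}z^n+Rr)$. We use Proposition \ref{holder} on
$\{\Lambda_T\le L\}$ and the bound $|z^n|\le R$ on its complement, and let $L\to\infty$. This gives
\begin{equation}\label{mod}
\lim_{r\to0}\limsup_n\sup_y\E\int_{[0,T]}\osc_{B_r(y)}JU^n(t)\,\mu_n(dt)=0 .
\end{equation}
By (\ref{en}), the atomic part of (\ref{mod}) implies the same property for $Je^n$ and the measure $dt$.
From (\ref{interp}) and (\ref{esmall}) we deduce that $Je^n(\cdot,y)\to0$ in $L^1(\Omega\times[0,T])$ for
every $y$.

Consequently the residuals
$$\mathcal R^n=\beta^n-F\big(t,\Phi_t(y),\Gamma_t^{-1}\Gamma_{[t]}z^n+\Gamma_t^{-1}Je^n\big)$$
of $\bar U^n$ are dominated and tend to $0$ locally in measure. Also $|g^n-g|\le K/n$. By Lemma \ref{ver}
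and Remark \ref{negl}, $\bar U^n(t,y)\to V(t,\Phi_t(y))$ in $L^1$, uniformly in $t$ and locally uniformly
in $y$. So $U^n$ is a Cauchy sequence in $L^1(\Omega\times[0,T]\times B)$ for every ball $B$.

Apply (\ref{interp}) to $U^n-U^{n'}$ and use (\ref{mod}). We see that, for every $y$, $JU^n(\cdot,y)$
converges in $L^1(\Omega\times[0,T])$. Hence the bounded sequences $z^n(\cdot,y)$ and $\beta^n(\cdot,y)$
converge in $L^2$. By Doob's inequality, $\bar U^n(\cdot,y)$ converges in $L^2(\Omega;C([0,T]))$. Choose a
subsequence along which this convergence is almost sure for all rational $y$, and $z^n$ converges almost
everywhere. As $J\bar U^n$ is dominated, $\bar U^n$ and $D\bar U^n$ converge almost surely, locally
uniformly, to continuous fields $U$ and $DU$. Moreover $D^2U(t,\cdot)$ is bounded uniformly in $t$, and so
it is weakly$^*$ continuous.

Testing against smooth functions identifies the limit of $z^n$ with $z$. Thus $|z(t,\cdot)|\le R$ for
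almost every $t$, and then for all $t$. Finally (\ref{mild}) is the limit of the definition of $\bar U^n$.
\end{proof}

\subsection{Continuity of the Hessian}

We keep the subsequence of Proposition \ref{conv}. We represent $z(t,\cdot)$ by the limit of its averages
over small balls, and by $0$ where this limit does not exist. Put
\begin{gather*}
v_k(t,y)=G^\infty_k(t,\Phi_t(y),z(t,y)),\qquad v_*=\sum_{k=0}^Nv_k,\\
S_k(t,y,r)=\esssup_{B_r(y)}v_k(t,\cdot),\qquad k\in\{0,\dots,N,*\}.
\end{gather*}
Sums over $k$ always run from $0$ to $N$. Clearly $S_*\le\sum_kS_k$.

Each $S_k$ is lower semicontinuous in $t$. In fact $G_k^\infty$ is continuous, and by its convexity the set
of functions $\zeta$ on a ball with $|\zeta|\le R$ and $G^\infty_k(t,\Phi_t,\zeta)\le S$ almost everywhere is
weakly closed in $L^2$.

For an interval $I$ we denote by $\langle\,\cdot\,\rangle_I$ the average over $s\in I$. If $I=\{T\}$, it
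denotes the value at $s=T$.

\begin{lemma}\label{limineq}
Let $y\in\R^d$ and $0<2\rho\le r\le1$, and put $\kappa=\kappa(d,\Lambda_T)$.
\begin{description}
\item[(i)] Let $I\subset[0,T]$ be a closed interval of positive length, or $I=\{T\}$. Almost surely, for all
$t<\min I$ and $0\le k\le N$,
$$S_k(t,y,\rho)\le\E_t\langle S_k(s,y,2\rho)\rangle_I+C\rho^{-2}(\max I-t)\,\E_t\Lambda_T^2 .$$
\item[(ii)] For almost every $t\le T-3\rho^2$, with $I=[t+2\rho^2,t+3\rho^2]$, almost surely
$$\sum_kS_k(t,y,\rho)\le\E_t\Big[\Big\langle(1-\kappa)\sum_kS_k(s,y,r)+\kappa S_*(s,y,r)\Big\rangle_I
+C\Lambda_T^2\frac{\rho^2}{r^2}\Big].$$
\end{description}
\end{lemma}

\begin{proof}
Let $I$ have positive length $|I|$, and average (\ref{subeq}) over $s\in I$. The differences $v_k^n-v_k$ are
bounded and tend to $0$ almost everywhere. By Remark \ref{negl},
\begin{equation}\label{avg}
\sup_{B_\rho(y)}v^n_k(t,\cdot)\le\E_{[t]}\Big[\sup_{B_\rho(y)}\langle P^n_{t,s}v_k(s,\cdot)\rangle_I
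+\frac{\eps_n}{|I|}\Big]+C(\max I-t+h),
\end{equation}
with $\eps_n\to0$ in $L^1$. By Proposition \ref{lin}(i) the measures $ds\,P^n_{t,s}(y',\cdot)$ and $ds\,\nu_s$
are absolutely continuous, so we may use essential suprema inside the average.

For (i), (\ref{cheb}) bounds the supremum on the right of (\ref{avg}) by
$$\langle S_k(s,y,2\rho)\rangle_I+C\Lambda_T^2\rho^{-2}(\max I-t).$$
For (ii) we use (\ref{harn}) with $S=S_k(s,y,r)$ and sum over $k$. Almost everywhere on $B_r(y)$ we have
$\sum_k(S_k-v_k)^+\ge\sum_kS_k-S_*$. The complement of $B_r(y)$ has mass at most $C\Lambda_T^2\rho^2/r^2$,
both for $\nu_s$ and for $P^n_{t,s}(y',\cdot)$. So the sum of the suprema is bounded by the expression in square
brackets in (ii).

These bounds do not depend on $n$. For almost every $t$, almost surely,
$S_k(t,y,\rho)\le\liminf_n\sup_{B_\rho(y)}v_k^n(t,\cdot)$. Letting $n\to\infty$ and using the continuity of
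martingales, we get (ii), and (i) for almost every $t$. In (i) the left side is lower semicontinuous in $t$ and
the right side is continuous, so the inequality extends to all $t<\min I$.

For $I=\{T\}$ we apply (\ref{cheb}) directly in (\ref{subeq}) with $s=T$, and use that
$v^n_k(T,\cdot)\to v_k(T,\cdot)$ locally uniformly, since $g$ is $C^2$.
\end{proof}

\begin{proposition}\label{cont}
Almost surely $z$ is continuous on $[0,T]\times\R^d$.
\end{proposition}

\begin{proof}
Let $\mathcal Z(t,y)$ be the set of all limits of sequences $z(s_j,y_j)$, where $(s_j,y_j)\to(t,y)$ and $y_j$ is
a Lebesgue point of $z(s_j,\cdot)$. These sets are nonempty and bounded by $R$, and their graph is closed. It is
enough to show that almost surely they are all singletons. The single element then depends continuously on
$(t,y)$, and for every $t$ it agrees with $z(t,\cdot)$ almost everywhere.

For $k\in\{0,\dots,N,*\}$, writing $G^\infty_*=\sum_kG^\infty_k$, set
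\begin{gather*}
\bar S_k(t,y,r)=\sup_{|s-t|<r}S_k(s,y,r),\\
\bar S_k(t,y)=\lim_{r\downarrow0}\bar S_k(t,y,r)=\max_{\zeta\in\mathcal Z(t,y)}G_k^\infty(t,\Phi_t(y),\zeta).
\end{gather*}
We always have $\bar S_*\le\sum_k\bar S_k$. Suppose that
\begin{equation}\label{equal}
\bar S_*(t,y)=\sum_k\bar S_k(t,y).
\end{equation}
Then one point $\zeta'\in\mathcal Z(t,y)$ maximizes all the functions $G_k^\infty$ at once. By (\ref{coneG}),
every $\zeta\in\mathcal Z(t,y)$ equals $\zeta'$. So (\ref{equal}) implies that $\mathcal Z(t,y)$ is a singleton.

\emph{Step 1: the final time.} Let $t\uparrow T$ in Lemma \ref{limineq}(i), with $I=\{T\}$ and rational $y,\rho$.
We get $\bar S_k(T,y')\le S_k(T,y,2\rho)$ for $y'\in B_\rho(y)$. Since $v_k(T,\cdot)$ is continuous,
$\bar S_k(T,\cdot)=v_k(T,\cdot)$. Hence (\ref{equal}) holds almost surely on $\{T\}\times\R^d$.

\emph{Step 2: stopping times.} Let $\tau\le T$ be a stopping time and $\xi$ an $\F_\tau$-measurable point of
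$\R^d$. We claim that (\ref{equal}) holds almost surely at $(\tau,\xi)$.

Take $\rho$ small and $r=\sqrt\rho$. Split $\Omega_\rho=\{\tau+14\rho^2\le T\}$ into countably many events
$\Omega'\in\F_\tau$, on each of which
$$i\rho^3\le\tau<(i+1)\rho^3,\qquad\xi\in B_\rho(y),$$
for a fixed integer $i$ and a fixed point $y$. Let $I=[(i+1)\rho^3,(i+2)\rho^3]$. The inequality in
Lemma \ref{limineq}(i) holds at all times near $\tau$, and its right side is continuous. Therefore its value at
$\tau$ bounds $\bar S_k(\tau,\xi)$ on $\Omega'$. By optional stopping,
$$\E\big[\mathbf 1_{\Omega'}\bar S_k(\tau,\xi)\big]\le
\E\big[\mathbf 1_{\Omega'}\big(\langle S_k(s,y,2\rho)\rangle_I+C\rho\Lambda_T^2\big)\big].$$
For $s\in I$ we have $\Omega'\in\F_s$. We sum over $k$ and apply Lemma \ref{limineq}(ii) at almost every $s\in I$,
with $2\rho$ in place of $\rho$. The times which then appear lie in $[\tau,\tau+14\rho^2]$, and
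$B_r(y)\subset B_{2r}(\xi)$. Adding over the events $\Omega'$ we obtain
$$
\E\Big[\mathbf 1_{\Omega_\rho}\sum_k\bar S_k(\tau,\xi)\Big]\le
\E\Big[\mathbf 1_{\Omega_\rho}\Big((1-\kappa)\sum_k\bar S_k(\tau,\xi,2r)+\kappa\bar S_*(\tau,\xi,2r)\Big)\Big]
+C\rho\,\E\Lambda_T^2 .
$$
As $\rho\to0$, bounded convergence gives
$$\E\Big[\mathbf 1_{\{\tau<T\}}\,\kappa\,\Big(\sum_k\bar S_k-\bar S_*\Big)(\tau,\xi)\Big]\le0 .$$
Since $\kappa>0$, this and Step 1 prove the claim.

\emph{Step 3: the first discontinuity.} Let $o(t,y)$ be the diameter of $\mathcal Z(t,y)$ in the maximum norm. It is
upper semicontinuous. It is also the infimum, over the small rational open cylinders containing $(t,y)$, of the
essential oscillation of $z$ on the cylinder; here we use weak$^*$ continuity. Hence its restriction to $t\le t_0$ is
jointly measurable with respect to the Borel sets and $\F_{t_0+}=\F_{t_0}$.

For an integer $j\ge1$, the random set $\mathcal K=\{(t,y):|y|\le j,\ o(t,y)\ge1/j\}$ is compact. Let $(\tau,\xi)$ be
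its lexicographically first point, and $(\tau,\xi)=(T,0)$ if it is empty. By the d\'ebut and measurable projection
theorems, $\tau$ is a stopping time and $\xi$ is $\F_\tau$-measurable. Step 2 gives $o(\tau,\xi)=0$ almost surely.
So $\mathcal K$ is almost surely empty, for every $j$.
\end{proof}

\subsection{Existence and uniqueness}

For $L>\Lambda_0$ let $\tau_L=T\wedge\inf\{t:\Lambda_t\ge L\}$. Almost surely $\tau_L=T$ for large $L$. If $\sigma^0$
does not depend on $x$, then $\tau_L=T$ for every such $L$.

\begin{theorem}\label{main}
Under Hypothesis \ref{H}, equation (\ref{hjb}) has a unique classical solution $u$, and $u(t,x)=V(t,x)$ almost surely
for every $(t,x)$. Moreover:
\begin{description}
\item[(a)] $|Du|+|D^2u|\le C$ on $[0,T]\times\R^d$, almost surely.
\item[(b)] For every $L>\Lambda_0$ there are $\alpha\in(0,1)$ and $C_L$ such that
$$\sup_y\E\int_0^{\tau_L}\osc_{B_r(y)}Ju(t,\Phi_t(\cdot))\,dt\le C_Lr^\alpha,\qquad r>0 .$$
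The map $y\mapsto Z(\cdot,y)\mathbf 1_{[0,\tau_L]}$, with values in $L^2(\Omega\times[0,T])$, has a bounded derivative
which is H\"older continuous of exponent $\alpha/2$.
\item[(c)] Almost surely $\psi\in L^2(0,T;H^1_{\rm loc}(\R^d))$, and (\ref{hjb}) holds for almost every $x$.
\end{description}
\end{theorem}

\begin{proof}
Put $u(t,x)=U(t,\Phi_t^{-1}(x))$ and $\beta(t,y)=F(t,\Phi_t(y),z(t,y))$. By Propositions \ref{conv} and \ref{cont},
$u(t,\cdot)$ is $C^2$, and $Ju(t,\Phi_t(y))=z(t,y)$ is continuous and bounded by $R$. Both sides of (\ref{mild}) are now
continuous in $y$ with values in $L^1(\Omega)$, so (\ref{mild}) holds for every $y$. The martingale representation theorem
gives (\ref{lagr}), with $y\mapsto Z(\cdot,y)$ continuous in $L^2$. This proves existence and (a).

If $u$ is any classical solution, Lemma \ref{ver} applies to $u(t,\Phi_t(\cdot))$ with $\mathcal R=0$. Taking
$y=\Phi_t^{-1}(x)$ we get $u(t,x)=V(t,x)$. So $u$ is unique, and then so is $Z$.

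The first estimate in (b) follows from Proposition \ref{holder} and Fatou's lemma. Let $\gamma=\alpha/2$ and
$\|\varphi\|^2=\E\int_0^{\tau_L}|\varphi|^2dt$. Up to time $\tau_L$ the fields $JU$ and $\beta$ are bounded, and by that
estimate they are $\gamma$-H\"older in $y$ for the norm $\|\cdot\|$. Convolve (\ref{lagr}) with a smooth compactly supported
kernel $k$ and apply It\^o's formula to the square. At every $y$,
$$\|Z*k\|^2\le\E|U(\tau_L)*k|^2+2\|U*k\|\,\|\beta*k\| .$$
Take $k=D^j(\chi_r-\chi_{r/2})$ with $j=1,2$ and $r\le1$. Since $\chi_r-\chi_{r/2}$ annihilates affine functions,
$$|U(\tau_L)*k|\le C_Lr^{2-j},\qquad\|U*k\|\le C_Lr^{2+\gamma-j},\qquad\|\beta*k\|\le C_Lr^{\gamma-j}.$$
Hence $\|Z*k\|\le C_Lr^{1+\gamma-j}$. In the same way $\|Z*D^j\chi_1\|\le C_L$. Summing over $r=2^{-i}$ we see that $DZ$
exists and is bounded, and that
$$\|DZ(y)-DZ(y')\|\le C_L\sum_{i\ge0}2^{-i\gamma}\min(1,2^i|y-y'|)\le C_L|y-y'|^\gamma .$$

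By (b), a jointly measurable version of $Z$ lies almost surely in $L^2(0,T;H^1_{\rm loc})$, and the same is true of $\psi$. The
field $u_r=(U*\chi_r)\circ\Phi^{-1}$ is an It\^o field which is smooth in $x$. The It\^o--Wentzell formula
\cite[Section 3.3]{Ku}, applied to $u_r\circ\Phi=U*\chi_r$, identifies its differential:
\begin{gather*}
-du_r=\big[(\beta*\chi_r)\circ\Phi^{-1}+\tfrac12\sigma^0\sigma^{0*}\!:\!D^2u_r+\sigma^0\!:\!D\psi_r\big]dt-\psi_r\,dW,\\
\psi_r=(Z*\chi_r)\circ\Phi^{-1}-\sigma^{0*}Du_r .
\end{gather*}
As $r\to0$, almost surely $u_r$, $Ju_r$ and $\beta*\chi_r$ converge locally uniformly, and $\psi_r\to\psi$ in
$L^2(0,T;H^1_{\rm loc})$. Thus (\ref{hjb}) holds as an identity in $L^2_{\rm loc}(\R^d)$, which proves (c).
\end{proof}

\begin{remark}
If $\sigma^0=0$, then $\psi=Z$, and (b) says that $u$ is of class $C^{2+\alpha/2}$ and $\psi$ of class $C^{1+\alpha/2}$ as
functions of $x$ with values in $L^2(\Omega\times[0,T])$. This is the kind of H\"older regularity used for linear equations in
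\cite{TW}. We do not claim that $D^2u$ is H\"older continuous for fixed $\omega$, nor that $D\psi$ is continuous for fixed
$(\omega,t)$.
\end{remark}

\section{Applications}\label{S5}

\subsection{Control of the volatility in a random environment}

Let $\xi$ be an It\^o process in $\R^k$ driven by $W$, whose drift and diffusion coefficients are bounded and progressively
measurable. No Markov property and no continuity in the path of $W$ are required. Suppose that $b,\sigma,f$ are deterministic
continuous functions of $(\xi_t,x,\theta)$, bounded together with their continuous first and second derivatives in $(\xi,x)$,
and that $\sigma\sigma^*\ge2\lambda I$. Let $g$ and $\sigma^0$ satisfy conditions 3 and 4 of Hypothesis \ref{H}.

Condition 1 is clear. In condition 2, the first term is estimated by It\^o's formula, and the other two by the Lipschitz
continuity of $\ba$ and $D\ba$ in $\xi$. By Theorem \ref{main}, the value function has a version with bounded and continuous
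first and second derivatives. Formula (\ref{identity}) of the Appendix becomes
$$
\mathcal C(t,x,\theta)-V(t,x)=\bar\E_t\int_t^T\big[\ell(s,X_s,\theta_s,JV(s,X_s))-F(s,X_s,JV(s,X_s))\big]ds .
$$
Hence a control is optimal if and only if $\theta_s$ minimizes $\ell(s,X_s,\cdot,JV(s,X_s))$ almost surely for almost every $s$.
The end of the Appendix shows also that this feedback rule, sampled on finer and finer time grids, produces a minimizing sequence
of controls.

\subsection{A control acting on the noise $W$}

We show that the control cannot be admitted in $\sigma^0$. Let $d=2$, $T\le1/2$, $\Theta=\{-1,1\}$ and $f=0$, let $W$ be one
dimensional, and consider
\begin{equation}\label{ex}
dX^1_s=\sqrt2\,d\widetilde W^1_s+\theta_s\sin(X^2_s)\,dW_s,\qquad dX_s^2=\sqrt2\,d\widetilde W^2_s,\qquad g(x)=\eta\,x_1 ,
\end{equation}
where $\eta$ is $\F_T$-measurable and $|\eta|\le1$. All the bounds in Hypothesis \ref{H} hold. The only change is that $\sigma^0$
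depends on $\theta$.

\begin{proposition}\label{counter}
For every $t_0\in[0,T)$ one can choose $\eta$ so that the value function of (\ref{ex}) satisfies, for all $x_1$,
$$\lim_{r\to0}\frac{V(t_0,x_1,r)-2V(t_0,x_1,0)+V(t_0,x_1,-r)}{r^2}=-\infty .$$
\end{proposition}

\begin{proof}
Let $k(s)=(s-t_0)^{-1/2}|\log(s-t_0)|^{-1}$ for $s>t_0$, and $k(s)=0$ otherwise. Then $k\in L^2(0,T)$. Let $\tau$ be the first
time at which $|\int_0^sk\,dW|=1$, and put $\eta=\int_0^{T\wedge\tau}k\,dW$. For the state starting at time $t_0$, the product rule
gives
$$\mathcal C(t_0,x,\theta)=\bar\E_{t_0}\int_{t_0}^T\theta_s\sin(X_s^2)\,k(s)\mathbf 1_{\{s<\tau\}}ds .$$
The process $X^2$ does not depend on the control and is independent of $W$. Therefore
$$V(t_0,x)=-\int_{t_0}^Tk(s)\P(\tau>s)\,\varphi(s-t_0,x_2)ds,\qquad
\varphi(s,x_2)=\E|\sin(x_2+\sqrt2\,\widetilde W^2_s)| .$$
As a distribution, $|\sin|''=2\sum_j\delta_{j\pi}-|\sin|$. Hence
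$$\partial_2^2\varphi(s,x_2)\ge(\pi s)^{-1/2}e^{-x_2^2/(4s)}-1 .$$
By Fatou's lemma, the upper limit of the second difference quotient is at most
$$-\int_{t_0}^Tk(s)\P(\tau>s)\big[(\pi(s-t_0))^{-1/2}-1\big]ds .$$
This equals $-\infty$, because $\P(\tau>s)\to1$ as $s\downarrow t_0$ and $1/(s|\log s|)$ is not integrable at $0$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{ver}. Given a control, consider the equation
$$dY_s=\hat b\,ds+(D\Phi_s)^{-1}\sigma\,d\widetilde W_s,\qquad Y_t=y ,$$
where $\hat b$ is given by (\ref{hat}), the derivatives of $\Phi_s$ are evaluated at $Y_s$, and $a,b,\sigma$ are evaluated at
$(s,\Phi_s(Y_s),\theta_s)$. The coefficients are bounded and Lipschitz with adapted finite constants, so there is a unique solution.
By the It\^o--Wentzell formula $\Phi_s(Y_s)$ solves (\ref{state}), and hence it equals $X_s$. Since $\widetilde W$ is a Wiener process
also for the filtration $\F_T\vee\bar\F_s$, the first assertion follows.

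Take a partition $t=s_0<\dots<s_l=T$. The variable $Y_{s_i}$ is $\bar\F_{s_i}$-measurable and $W,\widetilde W$ are independent. So the
assumption on $U$ gives
$$\bar\E_{s_i}\big[U(s_{i+1},Y_{s_i})-U(s_i,Y_{s_i})\big]=-\bar\E_{s_i}\int_{s_i}^{s_{i+1}}\beta(s,Y_{s_i})ds .$$
We apply It\^o's formula, in the filtration $\F_T\vee\bar\F_s$, to the $\F_T$-measurable $C^2$ function $U(s_{i+1},\cdot)$. This gives
$$
\bar\E_{s_i}\big[U(s_{i+1},Y_{s_{i+1}})-U(s_{i+1},Y_{s_i})\big]
=\bar\E_{s_i}\int_{s_i}^{s_{i+1}}\big(\hat a_s\!:\!D^2U+\hat b_s\cdot DU\big)(s_{i+1},Y_s)ds .
$$
Add these identities, condition on $\bar\F_t$, and let the mesh tend to $0$. The continuity of $JU$, the continuity of $\beta$ in $y$
and the domination allow us to pass to the limit. By (\ref{hat}),
$$\big(\hat a_s\!:\!D^2U+\hat b_s\cdot DU\big)(s,Y_s)=\ell(s,X_s,\theta_s,z(s,Y_s))-f(s,X_s,\theta_s).$$
Set $\mathcal D(s,y,\theta)=\ell(s,\Phi_s(y),\theta,z(s,y))-F(s,\Phi_s(y),z(s,y))\ge0$. We arrive at
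\begin{equation}\label{identity}
\mathcal C(t,\Phi_t(y),\theta)-U(t,y)
=\bar\E_t\Big[g(X_T)-U(T,Y_T)+\int_t^T\big(\mathcal D(s,Y_s,\theta_s)-\mathcal R(s,Y_s)\big)ds\Big].
\end{equation}

It remains to find controls for which $\E\int_t^T\mathcal D(s,Y_s,\theta_s)ds$ is arbitrarily small. Take the uniform partition with
$l$ intervals. Recursively, let the control on $[s_i,s_{i+1})$ be the first element $\theta^j$ of the dense sequence such that
$\mathcal D(s_i,Y_{s_i},\theta^j)<1/l$. For fixed $\omega$, the function $\mathcal D$ is bounded, and uniformly continuous on compact
sets. By (\ref{cheb}), given $W$, the laws of $Y_s$ are tight and $Y_s-Y_{s_i}\to0$ in probability as $l\to\infty$, uniformly in $i$ and
in $s\in[s_i,s_{i+1})$. So the conditional mean of the integral given $W$ tends to $0$. As $\mathcal D$ is dominated, its mean tends to
$0$ too. Together with (\ref{identity}) and $\mathcal D\ge0$, this proves the lemma. \qed

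\begin{thebibliography}{99}

\bibitem{CS} P. Cardaliaguet, P. E. Souganidis, On first order mean field game systems with a common noise,
\emph{Ann. Appl. Probab.} 32 (2022), 2289--2326.

\bibitem{Co} F. Confortola, Dissipative backward stochastic differential equations with locally Lipschitz nonlinearity,
\emph{Stochastic Process. Appl.} 117 (2007), 613--628.

\bibitem{Ev} L. C. Evans, Classical solutions of fully nonlinear, convex, second-order elliptic equations,
\emph{Comm. Pure Appl. Math.} 35 (1982), 333--363.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed.,
Springer, 1983.

\bibitem{Kr80} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{Kr87} N. V. Krylov, \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}, Reidel, 1987.

\bibitem{KS} N. V. Krylov, M. V. Safonov, A certain property of solutions of parabolic equations with measurable
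coefficients, \emph{Math. USSR Izv.} 16 (1981), 151--164.

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{LTY} Y. Li, S. Tang, Y. Ye, Uniform spatial Schauder estimates for general backward stochastic partial
differential equations with random coefficients, arXiv:2611.22285.

\bibitem{MDST} Q. Meng, Y. Dong, Y. Shen, S. Tang, Optimal controls of stochastic differential equations with jumps and
random coefficients: stochastic Hamilton--Jacobi--Bellman equations with jumps, arXiv:2011.04211.

\bibitem{Pe92} S. Peng, Stochastic Hamilton--Jacobi--Bellman equations, \emph{SIAM J. Control Optim.} 30 (1992), 284--304.

\bibitem{Pe99} S. Peng, Open problems on backward stochastic differential equations, in \emph{Control of Distributed
Parameter and Stochastic Systems}, Kluwer, 1999, 265--273.

\bibitem{Q17} J. Qiu, Weak solution for a class of fully nonlinear stochastic Hamilton--Jacobi--Bellman equations,
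\emph{Stochastic Process. Appl.} 127 (2017), 1926--1959.

\bibitem{Q18} J. Qiu, Viscosity solutions of stochastic Hamilton--Jacobi--Bellman equations,
\emph{SIAM J. Control Optim.} 56 (2018), 3708--3730.

\bibitem{Q26} J. Qiu, Existence and uniqueness of viscosity solutions for stochastic Hamilton--Jacobi--Bellman equations,
arXiv:2610.10806.

\bibitem{TW} S. Tang, W. Wei, On the Cauchy problem for backward stochastic partial differential equations in H\"older
spaces, \emph{Ann. Probab.} 44 (2016), 360--398.

\end{thebibliography}

\end{document}
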